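# Regularity and coherence of noncommutative projective planes of arbitrary growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be the algebra defined by a homogeneous twisted potential in $n$ variables. Suppose the Hessian has corank one along a single two-sided point sequence, with coordinates in any skew field. We prove that $A$ is then Artin–Schelter regular of dimension three, is graded coherent, and embeds in a skew field. We also prove a converse. This extends the regularity criterion of Artin, Tate and Van den Bergh to all numbers of generators and all degrees. It follows that a Zariski-generic potential defines a coherent 3-Calabi–Yau domain. Some hypothesis is necessary: we construct Koszul 3-Calabi–Yau algebras that are not coherent, one of which has nilpotent elements. This disproves the coherence conjectures of Bondal and Minamoto in the only dimension that remained open.

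## 1. Introduction

Throughout, $k$ is an algebraically closed field of any characteristic. Modules and ideals are graded, and $\operatorname{Hom}$ and $\operatorname{Ext}$ are summed over all degrees.

A finitely generated connected graded algebra $A$ is *regular of dimension $d$* if it has global dimension $d$ and, on both sides, $\operatorname{Ext}^i_A(k,A)$ is zero for $i\ne d$ and one-dimensional for $i=d$. No growth condition is imposed. The algebra is *right coherent* if every finitely generated right ideal is finitely presented. In that case the category $\operatorname{qgr}A$ of finitely presented modules modulo finite-dimensional ones is abelian. It plays the role of the coherent sheaves on a noncommutative $\mathbb P^{d-1}$.

### Potentials

Let $V$ have basis $x_1,\dots,x_n$. We assume throughout that
$$n\ge2,\qquad \ell\ge 3,\qquad (n,\ell)\neq(2,3),$$
and put $s=\ell-2$. A *twisted potential* is a tensor $w\in V^{\otimes \ell}$ such that
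$$w=\sum_i x_if_i=\sum_i f_i\,\nu(x_i)$$
for some $\nu\in GL(V)$. It is a *potential* if this holds with $\nu=1$, that is, if $w$ is cyclically invariant. Its algebra and its *Hessian* $H=(h_{ij})$ are defined by
$$A=k\langle x_1,\dots,x_n\rangle/(f_1,\dots,f_n),\qquad w=\sum_{i,j}x_ih_{ij}x_j .$$
Every regular algebra of dimension three generated in degree one has this form [AS, BM, DV]. The two basic questions are which $w$ give regular algebras, and which of those algebras are coherent.

### What was known

*Regularity.* For $(n,\ell)=(3,3)$ and $(2,4)$, the cases of polynomial growth, Artin, Tate and Van den Bergh proved that $A$ is regular exactly when $H$ has corank at most one at every point. It is then a noetherian domain [ATV1, ATV2]. For other $(n,\ell)$, Berger and Solotar record the determination of the 3-Calabi–Yau potentials as an open problem [BS]. Semicontinuity shows that potentials are Calabi–Yau outside a *countable* union of proper closed subsets [Bo, Gi].

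*Coherence.* Bondal conjectured that all regular algebras are coherent (see [P1]). Minamoto conjectured the same for higher preprojective algebras (see [Ge] and [HIO, Question 4.37]). Both conjectures hold in dimension two [P1, Mi]. Chan and Nyman extended the two-dimensional result to noncommutative symmetric algebras over division rings [CN], using the representation theory of hereditary rings. Gélinas disproved both conjectures in every dimension $d\ge4$, leaving $d=3$ open [Ge].

In dimension three, coherence was known for special families, for example those in [HOZ, P2]. By Koszul duality, the work of Henriques and Şega [HS] gives regularity and coherence for symmetric cubic tensors whose apolar algebra has an exact zero divisor.

### Results

Let $D$ be a division $k$-algebra. Regard a column $p\in D^n$ as a $k$-linear map $V\to D$, and evaluate tensors by
$$(v_1\cdots v_r)(p_1,\dots,p_r)=p_1(v_1)\cdots p_r(v_r).$$

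**Definition.** A *nondegenerate point* of $w$ over $D$ is a sequence $(p_j)_{j\in\mathbb Z}$ of nonzero vectors in $D^n$ such that, for all $i$ and $j$,
$$f_i(p_j,\dots,p_{j+s})=0,\qquad \operatorname{rank}H(p_{j+1},\dots,p_{j+s})=n-1. \tag{1}$$

For a module $M$ with a finite resolution by finitely generated free modules, put $\chi(M)=\sum_i(-1)^i\dim_k\operatorname{Tor}_i^A(M,k)$.

**Theorem A.** *For a twisted potential $w$, the following are equivalent.*

*(a) $w$ has a nondegenerate point over some division $k$-algebra.*

*(b) $A$ is regular of dimension three and right coherent, and $\chi(I)>0$ for every nonzero finitely generated right ideal $I$.*

*(c) $A$ embeds in a division $k$-algebra over which $H$ has rank $n-1$.*

*When these hold, $A$ is a domain, is coherent on both sides, and has Hilbert series $(1-nt+nt^{\ell-1}-t^\ell)^{-1}$. If $w$ is a potential, $A$ is 3-Calabi–Yau.*

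Condition (a) can be certified by a finite computation, and it holds generically.

**Theorem B.**

*(1) Suppose that nonzero vectors $p_1,\dots,p_{(n+1)s}\in k^n$ satisfy each condition in (1) whenever its indices are in range. Then the conditions of Theorem A hold.*

*(2) For every $(n,\ell)$, such vectors exist for all $w$ in a nonempty Zariski-open subset of the space of potentials. Thus a Zariski-generic potential defines a coherent 3-Calabi–Yau algebra that embeds in a skew field.*

For example, if $w$ is an alternating 3-form, one vector whose contraction with $w$ has rank $n-1$ suffices: take the constant sequence.

**Theorem C.** *There is a family $A_q$, $q\in k$, of Koszul 3-Calabi–Yau algebras on eight generators, none of which is left or right coherent. The algebra $A_1$ is a domain, and $A_0$ has a nonzero element of square zero.*

Let $\nabla A=(A_{j-i})_{0\le i,j<\ell}$ be the Beilinson algebra of a three-dimensional regular algebra $A$. Minamoto and Mori [MM, Theorems 4.12 and 4.14] proved the following. The algebra $\nabla A$ is 2-representation infinite. Its higher preprojective algebra has the same category of graded modules as $A$. If $A$ is coherent, then $D^b(\operatorname{qgr}A)\simeq D^b(\operatorname{mod}\nabla A)$. Coherence depends only on the category of graded modules, so we obtain:

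**Corollary D.** *Under the conditions of Theorem A, there is a Beilinson equivalence $D^b(\operatorname{qgr}A)\simeq D^b(\operatorname{mod}\nabla A)$. In general, the conjectures of Bondal and Minamoto both fail in dimension three.*

The algebras in Theorem C have exponential growth, so they do not bear on the conjecture that regular algebras of polynomial growth are noetherian domains. I do not know whether every coherent regular algebra of dimension three generated in degree one satisfies (a).

The proof of Theorem A shows that a sufficiently transcendental point behaves like a module of flat dimension one and detects every nonzero ideal. The use of point sequences comes from [ATV1]. The idea of deriving coherence from a skew field of flat dimension one comes from the work of Jaikin-Zapirain and Linton in global dimension two [JL].

## 2. The complex of a potential

We do not assume that $A$ is regular. Write $x$ and $f$ for the columns $(x_i)$ and $(f_i)$, and let $\nu(x_i)=\sum_j\Theta_{ij}x_j$. Then
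$$f=Hx,\qquad f^{T}\Theta=x^{T}H. \tag{2}$$

For a right module $M$ and a left module $X$, define a complex $K(M,X)$ in homological degrees $3,2,1,0$:
$$0\to M[w]X\xrightarrow{d_3}\bigoplus_iM[f_i]X\xrightarrow{d_2}\bigoplus_iM[x_i]X\xrightarrow{d_1}M\otimes_kX\to0 .$$
Each $M[\,\cdot\,]X$ is a copy of $M\otimes_kX$, with its grading shifted by the degree of the symbol. The maps are
$$\begin{aligned}
d_1(m[x_i]u)&=mx_i\otimes u-m\otimes x_iu,\\
d_2(m[f_i]u)&=m\,\partial(f_i)\,u,\\
d_3(m[w]u)&=\sum_i\big(mx_i[f_i]u-m[f_i]\nu(x_i)u\big),
\end{aligned}$$
where $\partial(v_1\cdots v_r)=\sum_a v_1\cdots v_{a-1}[v_a]v_{a+1}\cdots v_r$. Applying $\partial$ to the two expressions for $w$ gives $d_2d_3=0$.

Put $T_i(M,X)=H_i(K(M,X))$. These functors commute with direct limits and have long exact sequences in each variable. For any presentation of an algebra, the sequence
$$K_2(A,A)\to K_1(A,A)\to K_0(A,A)\to A\to0$$
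is exact. Hence
$$T_0(M,X)=M\otimes_AX,\qquad T_1(M,X)=\operatorname{Tor}_1^A(M,X).$$

The setting is left-right symmetric. Reversing words gives a twisted potential for $A^{op}$ with an isomorphic complex. Reversing a nondegenerate point gives one over $D^{op}$.

Call a module *torsion-free* if no nonzero element is killed by $V$.

**Lemma 2.1.** *If $X$ is torsion-free, then $T_3(M,X)=0$ for every $M$.*

*Proof.* Let $\xi\ne0$ be a 3-cycle, and let $\xi_j\in M\otimes X_j$ be its nonzero component with $j$ largest. The component of $d_3\xi$ involving $X_{j+1}$ shows that $(1\otimes\nu(x_i))\xi_j=0$ for all $i$. This is impossible. ∎

**Lemma 2.2.** *Suppose $T_2(A,A)=T_3(A,A)=0$. Then $T_i=\operatorname{Tor}_i^A$ for all $i$, and $A$ is regular of dimension three with the Hilbert series in Theorem A. If $w$ is a potential, $A$ is 3-Calabi–Yau.*

*Proof.* This is standard; compare [Bo, Gi]. The complex $K(A,A)$ is a free bimodule resolution of $A$. By (2), after a change of basis, $K(k,A)$ is the minimal resolution
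$$0\to A(-\ell)\xrightarrow{x}A(1-\ell)^n\xrightarrow{H}A(-1)^n\xrightarrow{x^T}A\to k\to0 .$$
The same matrices, acting on rows, give the resolution $K(A,k)$ of the left module $k$. The two resolutions are dual to each other up to shift. So $\operatorname{Ext}^i(k,A)$ is $k(\ell)$ for $i=3$ and zero otherwise.

If $w$ is cyclically invariant, the $(i,j)$ and $(j,i)$ entries of $d_2$ in $A\otimes A$ differ by the flip, and $d_3$ is dual to $d_1$ up to sign. Thus $K(A,A)$ is self-dual, which gives the Calabi–Yau property. ∎

## 3. Moving points

For a nondegenerate point over $D$, put $W_j=p_j(V)$. This is a nonzero finite-dimensional $k$-subspace of $D$. Call the point *moving* if, among any $s$ consecutive $W_j$, at least one has dimension greater than one.

By (2), the following three conditions are equivalent:
$$H(p_j,\dots,p_{j+s-1})\,p_{j+s}=0,\quad f(p_j,\dots,p_{j+s})=0,\quad p_j^TH(p_{j+1},\dots,p_{j+s})=0. \tag{3}$$

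**Lemma 3.1.** *A nondegenerate point that is not moving has the form $p_j=\bar p_jd_j$, where $d_j\in D^\times$ and $(\bar p_j)$ is a nondegenerate point over $k$.*

*Proof.* Suppose $W_{j+1},\dots,W_{j+s}$ are lines. Then $H(p_{j+1},\dots,p_{j+s})=\bar Hd$, where $d\in D^\times$ and $\bar H$ is a matrix over $k$ of rank $n-1$. The left and right kernels of $\bar H$ are each spanned by one vector over $k$. By (3), $W_j$ and $W_{j+s+1}$ are lines. By induction every $W_i$ is a line, and the assertion follows. ∎

Let $\Gamma\subset(\mathbb P^{n-1})^s$ be the reduced zero locus of $\det H$, a form of multidegree $(n,\dots,n)$. It is either the whole space or a hypersurface. So it has at most $ns$ irreducible components, each of dimension at least $s(n-1)-1\ge1$. Let $\Gamma^\circ\subset\Gamma$ be the open set where $H$ has rank $n-1$.

For $y=(p_1,\dots,p_s)\in\Gamma^\circ$, let $p_{s+1}$ and $p_0$ span the right and left kernels of $H(y)$. Put
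$$\sigma(y)=(p_2,\dots,p_{s+1}),\qquad\tau(y)=(p_0,\dots,p_{s-1}).$$
The kernels are given locally by a column and a row of the adjugate matrix, so $\sigma$ and $\tau$ are morphisms. By (3), they map $\Gamma^\circ$ into $\Gamma$. They restrict to mutually inverse isomorphisms between the open sets $\Gamma^\circ\cap\sigma^{-1}\Gamma^\circ$ and $\Gamma^\circ\cap\tau^{-1}\Gamma^\circ$.

The hypothesis of Theorem B(1) says exactly that the open set
$$\Gamma'=\{y: y,\sigma y,\dots,\sigma^{ns}y\in\Gamma^\circ\}$$
is nonempty.

**Lemma 3.2.** *If $\Gamma'\neq\emptyset$, or if $w$ has a nondegenerate point, then $w$ has a moving nondegenerate point.*

*Proof.* By Lemma 3.1, we may assume $\Gamma'\ne\emptyset$. Then $\Gamma'$ contains the generic point of a component of $\Gamma$. This point and its first $ns$ iterates lie in $\Gamma^\circ$, and all are generic points of components. Two of them coincide.

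Hence some generic point $\eta$ has a periodic $\sigma$-orbit inside $\Gamma^\circ$, and $\tau$ runs through that orbit backwards. The canonical $k(\eta)$-valued point of $\Gamma$ therefore has a two-sided orbit in $\Gamma^\circ(k(\eta))$. Choosing coordinates gives a nondegenerate point over $k(\eta)$. Since $\eta$ is not a closed point, Lemma 3.1 shows that it is moving. ∎

**Until the end of Section 5, fix a moving nondegenerate point over $D$.** Define a left module $P$ and a right module $P'$ by
$$P=\bigoplus_{j\in\mathbb Z}\epsilon_jD,\qquad \deg\epsilon_j=-j,\qquad v\cdot\epsilon_jd=\epsilon_{j-1}\,p_j(v)\,d,$$
$$P'=\bigoplus_{j\in\mathbb Z}De_j,\qquad \deg e_j=j,\qquad de_j\cdot v=d\,p_{j+1}(v)\,e_{j+1},$$
for $v\in V$. Both are torsion-free, and the left-right symmetry exchanges them.

In each internal degree, $K(k,P)$ is a complex of right $D$-spaces
$$0\to D\to D^n\to D^n\to D\to0 .$$
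The outer maps are nonzero. The middle map is an evaluation of $H\Theta^{-1}$, so it has rank $n-1$. Therefore
$$K(k,P)\ \text{is exact.} \tag{4}$$

**Lemma 3.3.**

*(i) For every nonzero homogeneous $u\in P$, we have $\dim_kA_ru>\lfloor r/s\rfloor$.*

*(ii) For every $a\in\mathbb Z$ there is a submodule $L\subset P$ such that $P/L$ is torsion-free, $L_a\neq0$, and $L_i=0$ for $i\le a-s$.*

*Proof.* For nonzero finite-dimensional $k$-subspaces $U,W\subset D$, we claim that
$$\dim UW\ge\dim U,\quad\text{with equality only if }\dim W=1. \tag{5}$$
The inequality is clear. Equality gives $Ub=Uc$ for all nonzero $b,c\in W$. Right multiplication by $bc^{-1}$ then has an eigenvector in $U$, so $bc^{-1}\in k$. This proves (5).

Part (i) follows because $A_r\,\epsilon_jd=\epsilon_{j-r}W_{j-r+1}\cdots W_j\,d$.

For (ii), put $j=-a$ and
$$L=\{u\in P: A_ru\subset A\epsilon_j\text{ for all large }r\}.$$
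This submodule contains $\epsilon_j$, and $P/L$ is torsion-free. Suppose $0\ne\epsilon_{j+e}d\in L$ with $e\ge s$. For large $r$, the space $U=W_{j-r+1}\cdots W_j$ then satisfies
$$U\,W_{j+1}\cdots W_{j+e}\,d\subset U .$$
Since the point is moving, this contradicts (5). ∎

## 4. Regularity

**Proposition 4.1.** *For every right module $M$ and every left module $X$, we have $T_2(M,P)=0$ and $T_2(P',X)=0$.*

*Proof.* By symmetry it suffices to prove the first assertion. By taking direct limits, we may assume that $M$ is finitely generated, hence bounded below.

Write the differential of $K(M,P)$ as $d'+d''$, where $d'$ preserves the degree of the $M$-factor and $d''$ raises it. With differential $d'$ the complex is $M\otimes_kK(k,P)$, which is exact by (4).

Let $z$ be a homogeneous 2-cycle. Its component of lowest $M$-degree is a $d'$-cycle, so it equals $d'\xi_j$ for some $\xi_j$. Replace $z$ by $z-d_3\xi_j$ and repeat. This produces a possibly infinite sum
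$$\xi=\sum_{j\ge j_0}\xi_j,\qquad \xi_j\in M_j\otimes P_{c-j},\qquad d_3\xi=z,$$
for a fixed integer $c$. We show that the sum is finite.

Since $z$ is a finite sum, there is an $m$ such that
$$\xi_j\,v=\nu(v)\,\xi_{j+1}\qquad(j\ge m,\ v\in V).$$
Here right multiplication acts on the $M$-factor and left multiplication on the $P$-factor. Iterating gives
$$\xi_m\,v_1\cdots v_r=\nu(v_1)\cdots\nu(v_r)\,\xi_{m+r}. \tag{6}$$

Choose a finite-dimensional $k$-subspace $U\subset P$ with $\xi_m\in M\otimes U$. The left side of (6) always lies in $M\otimes U$. If $\xi_{m+r}\neq0$, apply a suitable linear form to the $M$-factor. This gives a nonzero homogeneous $u\in P$ with $A_ru\subset U$. By Lemma 3.3(i), that is impossible for large $r$. So $\xi$ is a finite sum and $z$ is a boundary. ∎

Call a right module $Y$ *good* if it is torsion-free and $T_2(Y,X)=0$ for every torsion-free left module $X$. Shifts and extensions of good modules are good. So is any submodule $Y'$ of a good module $Y$, by Lemma 2.1 and the exact sequence
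$$T_3(Y/Y',X)\to T_2(Y',X)\to T_2(Y,X).$$
By Proposition 4.1, $P'$ is good.

**Proposition 4.2.** *The right module $A$ is good. Moreover, if $N$ is a right ideal such that $N\otimes_AP$ vanishes in $s$ consecutive degrees, then $N=0$.*

*Proof.* Let $J$ be a set of $s$ consecutive integers, and let $N$ be a right ideal with $(N\otimes_AP)_j=0$ for $j\in J$. The choice $N=0$ is allowed.

Let $\mathcal I$ be the set of right ideals $I'\supset N$ such that $A/I'$ is good. It contains $A$ and is closed under finite intersections. Put $I=\bigcap_{I'\in\mathcal I}I'$. Both assertions follow once we show that $I\in\mathcal I$ and $I=0$.

*Step 1: $I\in\mathcal I$.* Each $A_i$ is finite-dimensional. So for every $m$, some $I'\in\mathcal I$ agrees with $I$ in all degrees at most $m$. It follows that $A/I$ is torsion-free.

Let $X$ be finitely generated and torsion-free. In any fixed internal degree, $K(A/I,X)$ and $K(A/I',X)$ agree once $m$ is large. Thus $T_2(A/I,X)=0$. Direct limits give the same for every torsion-free $X$.

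*Step 2: $(I\otimes_AP)_j=0$ for $j\in J$.* Otherwise, choose a nonzero right $D$-linear form $\lambda:(I\otimes_AP)_j\to D$. Define
$$\theta:I\to P',\qquad \theta(a)=\lambda(a\otimes\epsilon_{i-j})\,e_{i-j}\quad(a\in I_i).$$
The formulas defining $P$ and $P'$ show that $\theta$ is a nonzero homogeneous $A$-linear map. It kills $N$, because $(N\otimes_AP)_j=0$.

The module $A/\ker\theta$ is an extension of $A/I$ by a shifted submodule of $P'$, so it is good. Hence $\ker\theta\in\mathcal I$. This contradicts $\ker\theta\subsetneq I$.

*Step 3: $I=0$.* Suppose not, and let $b$ be the lowest degree of $I$. By Lemma 3.3(ii), there is a submodule $L\subset P$, with $P/L$ torsion-free, whose lowest degree $c$ satisfies $b+c\in J$. Consider the exact sequence
$$T_2(A/I,P/L)\to T_1(I,P/L)\to T_1(A,P/L).$$
The first term vanishes by Step 1, and the last vanishes because $T_1=\operatorname{Tor}_1$. Hence $I\otimes_AL\to I\otimes_AP$ is injective. But
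$$(I\otimes_AL)_{b+c}=I_b\otimes_kL_c\ne0,$$
which contradicts Step 2. ∎

By symmetry, $A$ is also torsion-free as a left module. Proposition 4.2 now gives $T_2(A,A)=0$, and Lemma 2.1 gives $T_3(A,A)=0$. So all conclusions of Lemma 2.2 hold. In particular, **$A$ is regular of dimension three**.

## 5. Coherence

Let $I$ be a finitely generated right ideal, and put $M=A/I$. Choose an exact sequence
$$0\to Z\to F\to I\to0$$
with $F$ finitely generated and free. We must show that $Z$ is finitely generated.

**Lemma 5.1.** *$\operatorname{Ext}^b_A(M,A)$ is bounded below for $b=0,1,2$.*

*Proof.* We have $\operatorname{Tor}_1(I,P)=\operatorname{Tor}_2(M,P)=0$. So $Z\otimes_AP$ embeds in $F\otimes_AP$, and it has finite $D$-dimension in each degree. Choose a finitely generated $G\subset Z$ such that $(Z/G)\otimes_AP$ vanishes in degrees $1,\dots,s$.

By Proposition 4.2, every homogeneous map $Z/G\to A$ has zero image. Hence $\operatorname{Hom}(Z,A)$ embeds in $\operatorname{Hom}(G,A)$, which is bounded below. The three Ext groups are subquotients of $A$, $\operatorname{Hom}(F,A)$ and $\operatorname{Hom}(Z,A)$ respectively. ∎

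The rest of the argument is a form of local duality (compare [VdB]), which we carry out directly. Let $E=\bigoplus_{r\ge0}\operatorname{Hom}_k(A_r,k)$ be the graded dual bimodule, concentrated in nonpositive degrees. Consider the right modules
$$C_b=\operatorname{Tor}_b^A(M,E).$$
The graded dual of $C_b$ is $\operatorname{Ext}^b(M,A)$. By Lemma 5.1, $C_0$, $C_1$ and $C_2$ are bounded above.

By the same duality and regularity, $\operatorname{Tor}_a(E,k)$ is $k(-\ell)$ for $a=3$ and zero otherwise. Tensor $E$ with free resolutions of $M$ and of the left module $k$. The resulting double complex gives a spectral sequence
$$\operatorname{Tor}_a(C_b,k)\ \Longrightarrow\ \operatorname{Tor}_{a+b-3}(M,k)(-\ell).$$
Since $k$ has a finite resolution by finitely generated free modules, the terms with $b\le2$ are bounded above. Therefore
$$\operatorname{Tor}_a(C_3,k)_j\cong\operatorname{Tor}_a(M,k)_{j-\ell}\qquad(j\gg0). \tag{7}$$

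**Lemma 5.2.** *$C_3$ is bounded above.*

*Proof.* Taking $a=0$ in (7) gives an $m$ such that $(C_3)_{m+r}=(C_3)_mA_r$ for all $r\geq0$. An element of $(C_3)_m=T_3(M,E)_m$ is a finite sum
$$\xi=\sum_{r\ge0}\xi_r,\qquad \xi_r\in M_{m-\ell+r}\otimes E_{-r},\qquad d_3\xi=0 .$$
As in Lemma 2.1, its nonzero component with least $r$ is killed by the left action of $V$ on $E$. For $r>0$, no nonzero element of $E_{-r}$ is killed by $V$. Hence $\xi\mapsto\xi_0$ is injective, and $(C_3)_m$ is finite-dimensional.

Each element of $E$, and hence each element of $C_3$, is killed on the right by $A_r$ for large $r$. Thus $(C_3)_mA_r=0$ for large $r$. ∎

Now take $a=2$ in (7). It shows that $\operatorname{Tor}_2(M,k)=\operatorname{Tor}_1(I,k)$ is bounded above. The exact sequence
$$\operatorname{Tor}_1(I,k)\to Z\otimes_Ak\to F\otimes_Ak$$
shows that $Z\otimes_Ak$ is bounded above. Since $Z\subset F$ is bounded below and finite-dimensional in each degree, it is finitely generated. So **$A$ is right coherent**, and by symmetry left coherent.

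In particular, $I$ has a finite resolution by finitely generated free modules. For $i\ge1$ we have $\operatorname{Tor}_i(I,P)=\operatorname{Tor}_{i+1}(M,P)=0$, by Proposition 4.1 and Lemma 2.1. Tensoring the resolution with $P$ gives
$$\chi(I)=\dim_D(I\otimes_AP)_j\quad\text{for every }j.$$
If $I\ne0$, this is positive by Proposition 4.2. We have proved (a)$\Rightarrow$(b).

## 6. The skew field

The implication (c)$\Rightarrow$(a) is immediate: take every $p_j$ to be the restriction of the embedding to $V$. For (b)$\Rightarrow$(c) we use the following theorem.

**Theorem (Malcolmson [Ma]).** *Let $\operatorname{rk}$ assign a nonnegative integer to each matrix over a ring. Suppose that*
$$\operatorname{rk}(1)=1,\qquad \operatorname{rk}(\phi\psi)\le\min(\operatorname{rk}\phi,\operatorname{rk}\psi),\qquad \operatorname{rk}\begin{pmatrix}\phi&\theta\\0&\psi\end{pmatrix}\ge\operatorname{rk}\phi+\operatorname{rk}\psi,$$
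*with equality in the last condition when $\theta=0$. Then $\operatorname{rk}$ is the rank function induced by a homomorphism to a division ring.*

Assume (b). By coherence, a finitely generated submodule $I$ of a free module has a finite filtration whose factors are shifts of finitely generated right ideals. So $\chi(I)\ge0$, with equality only for $I=0$.

For a finitely generated submodule $U$ of a free module $F$ of any rank, put
$$\rho(U)=\min\{\chi(I):U\subset I\subset F,\ I\text{ finitely generated}\}.$$
This is monotone in $U$ and positive for $U\ne0$. It has three further properties, in which all modules are finitely generated by coherence.

1. If $\alpha$ is a homogeneous map of free modules, then $\rho(\alpha U)\le\rho(U)$. This holds because $\chi(\alpha I)=\chi(I)-\chi(I\cap\ker\alpha)$.
2. We have $\rho(U+U')+\rho(U\cap U')\le\rho(U)+\rho(U')$. This holds because $\chi(I+I')+\chi(I\cap I')=\chi(I)+\chi(I')$.
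3. If $U\subset F\oplus F'$ and $\pi$ is the projection to $F'$, then $\rho(U)\ge\rho(U\cap F)+\rho(\pi U)$. This holds because $\chi(I)=\chi(I\cap F)+\chi(\pi I)$.

Let $\phi=\sum_d\phi_d$ be any $a\times b$ matrix over $A$, where $\phi_d$ has entries in $A_d$. Define a graded map
$$\tilde\phi:\bigoplus_{j\in\mathbb Z}A(j)^b\to\bigoplus_{j\in\mathbb Z}A(j)^a$$
with components $\phi_d:A(j)^b\to A(j+d)^a$. Then $\widetilde{\phi\psi}=\tilde\phi\tilde\psi$. Let $U_{[i,m]}$ be the image of $\bigoplus_{i\le j\le m}A(j)^b$, and put $\rho_m(\phi)=\rho(U_{[1,m]})$.

Apply property 2 to $U_{[1,m]}$ and $U_{[2,m+1]}$. By monotonicity and shift invariance,
$$\rho_{m+1}+\rho_{m-1}\le2\rho_m .$$
So the differences $\rho_{m+1}-\rho_m$ form a nonincreasing sequence of nonnegative integers. Hence
$$\operatorname{rk}\phi=\lim_{m\to\infty}\rho_m(\phi)/m$$
exists and is a nonnegative integer.

We check Malcolmson's conditions. Property 1 gives $\rho_m(\phi\psi)\le\rho_m(\psi)$. Monotonicity gives $\rho_m(\phi\psi)\le\rho_{m+e}(\phi)$, where $e$ bounds the degrees occurring in $\psi$. The conditions on block matrices follow from properties 1–3.

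Next let $0\ne a\in A$ have lowest component of degree $d$. Property 3, applied to the projection onto $A(1+d)$, gives $\rho_m(a)\ge\rho_{m-1}(a)+1$. Also $\rho_m(a)\le m$ by property 1. Hence $\operatorname{rk}a=1$. In particular $\operatorname{rk}(1)=1$.

Malcolmson's theorem now gives a homomorphism $A\to D$, and it is injective. Replace $D$ by the division subring generated by $A$, so that $k$ is central.

It remains to compute the rank of $H$. Since $H$ is homogeneous, $\operatorname{rk}H=\rho(U)$, where $U\subset A(-1)^n$ is its image. We have $A(-1)^n/U\cong A_{\ge1}$. Regularity gives $\dim\operatorname{Tor}_i(k,k)=\dim\operatorname{Tor}_{3-i}(k,k)$, so $\chi(k)=0$ and $\chi(U)=n-1$. For any finitely generated $I\supset U$, the quotient $I/U$ is isomorphic to a right ideal, so $\chi(I)\ge n-1$. Thus $\operatorname{rk}H=n-1$.

This completes the proof of Theorem A. ∎

**Example.** Noncommutative $D$ are needed in Theorem A. Write $\operatorname{cyc}$ for the sum of all cyclic rotations of a word, extended linearly. For $g\ge2$, let
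$$w=\sum_{i=1}^g\operatorname{cyc}(z[u_i,v_i])-z^3 .$$
The relations say that $z$ is central and $\sum_i[u_i,v_i]=z^2$. Send $z$ to $1$, send $u_1,v_1$ to the generators of the Weyl skew field, and send the other variables to $0$. The $u,v$ block of $H$ is then invertible, so this gives a constant nondegenerate point.

There is no nondegenerate point over a commutative field. Nondegeneracy would force $p_j(z)\ne0$ for all $j$. After normalizing $p_j(z)=1$, centrality makes the sequence constant, and the last relation reads $0=1$.

## 7. Proof of Theorem B

Part (1) is Lemma 3.2.

For (2), let $S$ be the open set of potentials for which $\det H$ is not identically zero. The equation $\det H=0$ defines a family of hypersurfaces in $S\times(\mathbb P^{n-1})^s$. This family is flat over $S$, so its projection to $S$ is an open map.

The adjugate formula defines $\sigma$ in families. Therefore the sets $\Gamma'$ of Section 3 form an open subset of the total space. It follows that
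$$\{w\in S:\Gamma'\ne\emptyset\}$$
is open. We show that it is nonempty.

Take $w=\sum_{i\ge2}\operatorname{cyc}(x_1^sx_i^2)$. At vectors $p_j=(1,u_j)$ with $u_j\in k^{n-1}$, its Hessian is
$$H(p_1,\dots,p_s)=\begin{pmatrix}\sum_{a=1}^{s-1}u_a\cdot u_{a+1}&u_s^T\\ u_1&I_{n-1}\end{pmatrix}.$$
So the constant sequence $p_j=(1,0)$ is a nondegenerate point. The determinant is
$$\sum_{a=1}^{s-1}u_a\cdot u_{a+1}-u_s\cdot u_1,$$
which is a nonzero polynomial unless $s=2$.

When $s=2$, add $x_2^4$ to $w$. The constant point remains nondegenerate, and the determinant at $u_1=u_2=(t,0,\dots,0)$ becomes $t^4$. ∎

## 8. Proof of Theorem C

Take generators $a_i,b_j,c_{ij}$ with $i,j\in\{1,2\}$. Put $q_{11}=q$ and $q_{ij}=1$ otherwise. Let $A=A_q$ be the algebra of the potential
$$w=\sum_{i,j}\operatorname{cyc}\big((a_ib_j-q_{ij}b_ja_i)\,c_{ij}\big).$$
Its relation space $R$ is spanned by the eight elements
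$$a_ib_j-q_{ij}b_ja_i,\qquad \sum_j(b_jc_{ij}-q_{ij}c_{ij}b_j),\qquad \sum_i(c_{ij}a_i-q_{ij}a_ic_{ij}).$$

The construction is a Calabi–Yau completion in the sense of Keller [Ke]. Its Koszul dual counterpart, the trivial extension, was used by Roos to produce other pathologies [Ro]. The incoherence comes from an algebra version of Stallings's example in the product of two free groups.

**The Calabi–Yau property.** Use the degree-lexicographic order with
$$a_2>a_1>c_{22}>c_{12}>c_{21}>c_{11}>b_2>b_1 .$$
For every $q$, the leading words of the relations are
$$a_ib_j,\qquad c_{i2}b_2,\qquad a_2c_{2j}.$$
Their only overlap is $a_2c_{22}b_2$. So exactly $64+64-1=127$ words of length three contain a leading word.

On the other hand, $0\ne w\in VR\cap RV$, so $\dim(VR+RV)\le127$. Hence the words of length three that contain no leading word are linearly independent in $A$.

By the PBW theorem for quadratic algebras [PP, Chapter 4], the relations form a Gröbner basis and $A$ is Koszul. Moreover, the Koszul dual has a basis indexed by the words all of whose length-two subwords are leading words. Its graded dimensions are therefore $1,8,8,1$. Thus the Koszul resolution of $k$ is exactly $K(k,A)$.

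The augmented complex $K(A,A)\to A$ consists of bounded-below free left modules, and it becomes exact after applying $k\otimes_A-$. By graded Nakayama it is exact. Lemma 2.2 shows that $A$ is regular and 3-Calabi–Yau.

**Failure of coherence.** Let
$$B=k\langle a_1,a_2,b_1,b_2\rangle/(a_ib_j-q_{ij}b_ja_i),\qquad M=B/\big(a_1B+b_1B+(a_2-b_2)B\big).$$
The generator $m$ of $M$ satisfies $ma_2^r=mb_2^r$ for all $r$. This element is killed by $a_1$, which commutes with $b_2$, and by $b_1$, which commutes with $a_2$. Hence $M\cong k[t]$, where $a_1,b_1$ act as $0$ and $a_2,b_2$ act as $t$.

Let $R_B$ be the relation space of $B$. The leading words $a_ib_j$ have no overlaps, so the left module $k$ has the resolution
$$0\to B\otimes R_B\to B\otimes B_1\to B\to k\to0 .$$
Therefore
$$\operatorname{Tor}_2^B(M,k)=\ker(M\otimes R_B\to M\otimes B_1).$$
This kernel contains $t^r\otimes(a_1b_1-qb_1a_1)$ for every $r$, so it is infinite-dimensional. Hence the kernel of the row
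$$(a_1,\ b_1,\ a_2-b_2):B^3\to B$$
is not finitely generated.

Setting all $c_{ij}=0$ defines a retraction $A\to B$ of the natural map $B\to A$. The retraction maps the kernel of the same row over $A$ onto its kernel over $B$. So the kernel over $A$ is not finitely generated, and the right ideal
$$a_1A+b_1A+(a_2-b_2)A$$
is not finitely presented. The same argument works on the left.

**Zero divisors.** For $q=1$, all relations are Lie elements. The algebra is then a universal enveloping algebra, hence a domain. For $q=0$, we have $a_1b_1=0$, while $b_1a_1$ contains no leading word and so is nonzero. Thus $(b_1a_1)^2=0$. ∎

## References

[AS] M. Artin, W. Schelter, *Graded algebras of global dimension 3*, Adv. Math. 66 (1987).

[ATV1] M. Artin, J. Tate, M. Van den Bergh, *Some algebras associated to automorphisms of elliptic curves*, The Grothendieck Festschrift I, Birkhäuser, 1990.

[ATV2] M. Artin, J. Tate, M. Van den Bergh, *Modules over regular algebras of dimension 3*, Invent. Math. 106 (1991).

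[BM] R. Berger, N. Marconnet, *Koszul and Gorenstein properties for homogeneous algebras*, Algebr. Represent. Theory 9 (2006).

[BS] R. Berger, A. Solotar, *A criterion for homogeneous potentials to be 3-Calabi–Yau*, arXiv:1203.3029.

[Bo] R. Bocklandt, *Graded Calabi Yau algebras of dimension 3*, J. Pure Appl. Algebra 212 (2008).

[CN] D. Chan, A. Nyman, *A representation theoretic study of noncommutative symmetric algebras*, arXiv preprint, October 2017.

[DV] M. Dubois-Violette, *Multilinear forms and graded algebras*, J. Algebra 317 (2007).

[Ge] V. Gélinas, *Contributions to the stable derived categories of Gorenstein rings*, PhD thesis, Toronto, 2018; arXiv:2610.32074.

[Gi] V. Ginzburg, *Calabi–Yau algebras*, arXiv:math/0612139.

[HIO] M. Herschend, O. Iyama, S. Oppermann, *$n$-representation infinite algebras*, Adv. Math. 252 (2014).

[HOZ] J.-W. He, F. Van Oystaeyen, Y. Zhang, *Graded 3-Calabi–Yau algebras as Ore extensions of 2-Calabi–Yau algebras*, arXiv:1303.5293.

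[HS] I. Henriques, L. Şega, *Free resolutions over short Gorenstein local rings*, arXiv:0904.3510.

[JL] A. Jaikin-Zapirain, M. Linton, *On the coherence of one-relator groups and their group algebras*, Ann. of Math. 201 (2025).

[Ke] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).

[Ma] P. Malcolmson, *Determining homomorphisms to skew fields*, J. Algebra 64 (1980).

[Mi] H. Minamoto, *Ampleness of two-sided tilting complexes*, Int. Math. Res. Not. (2012).

[MM] H. Minamoto, I. Mori, *The structure of AS-Gorenstein algebras*, Adv. Math. 226 (2011).

[P1] D. Piontkovski, *Coherent algebras and noncommutative projective lines*, J. Algebra 319 (2008).

[P2] D. Piontkovski, *Noncommutative Grassmannian of codimension two has coherent coordinate ring*, arXiv:1401.6549.

[PP] A. Polishchuk, L. Positselski, *Quadratic Algebras*, University Lecture Series 37, AMS, 2005.

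[Ro] J.-E. Roos, *Three-dimensional manifolds, skew-Gorenstein rings and their cohomology*, arXiv:1005.2919.

[VdB] M. Van den Bergh, *Existence theorems for dualizing complexes over non-commutative graded and filtered rings*, J. Algebra 195 (1997).
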